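\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\tc}{\tilde c}
\DeclareMathOperator{\dist}{dist}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}

\title{The $\Gamma$-Limit at the Branching Scale of a Variational Model for Lithium-Ion Batteries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the phase field energy of Cogswell and Bazant for a partially charged electrode particle,
$$I_\epsilon[u,c]=\int_\Omega\Big(f(c)+\epsilon^2|\nabla c|^2+\C(e(u)-ce_0):(e(u)-ce_0)\Big)\,dx,$$
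when the particle is held at its boundary. The dimension is arbitrary, and the two phases need not be elastically compatible. The phases then form branching stripes, whose energy exceeds the bulk value by an amount of order $\epsilon^{2/3}$. Assuming that the elastically softest directions are nondegenerate and linearly independent, we go beyond this scaling law and identify the $\Gamma$-limit at order $\epsilon^{2/3}$. It is a nonlocal functional of a partition of $\Omega$ into regions, each carrying one family of stripes. In the plane it is explicit up to one constant: every chord of a region, taken along its stripes, costs the cube root of its length. We obtain the sharp asymptotics of the minimal energy and of the total area of the phase boundaries, and we show that the shape of the particle can force two families of stripes to coexist.
\end{abstract}

\noindent\textbf{Key words:} Gamma convergence, lithium-ion batteries, linear elasticity, branching

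\noindent\textbf{AMS Classifications:} 49J45, 74G65, 74N15

\section{Introduction}

A partially charged particle of lithium iron phosphate, a common cathode material, does not store its lithium evenly. It separates into a lithium-rich and a lithium-poor phase whose lattices differ by several percent. As long as the crystal stays coherent, elasticity decides how these phases are arranged. In simulations of a phase field model, Cogswell and Bazant \cite{CB} found stripes oriented along elastically preferred planes. This paper determines the asymptotic energy of such stripes, and the way they fill a particle that is held at its boundary.

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded open set that is star-shaped with respect to a ball; in particular its boundary is Lipschitz. The energy of \cite{CB} is
\begin{equation}\label{I}
I_\epsilon[u,c]:=\int_\Omega\Big(f(c)+\epsilon^2|\nabla c|^2+|e(u)-ce_0|_\C^2\Big)\,dx,
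\end{equation}
where
$$f(c):=\omega c(1-c)+KT\big(c\log c+(1-c)\log(1-c)\big),\qquad KT>0 .$$
Here $c\in H^1(\Omega;[0,1])$ is the lithium concentration, $u\in H^1(\Omega;\R^n)$ is the displacement, and $e(u)$ is its symmetrized gradient. The misfit $e_0$ is a symmetric matrix, $\C$ is a symmetric positive definite map on symmetric matrices, and $|X|^2_\C:=\C X:X$. We prescribe the state of charge $m$ and hold the boundary at the corresponding mean lattice. A pair $(u,c)$ is called \emph{admissible} if
\begin{equation}\label{adm}
\int_\Omega c\,dx=m|\Omega|,\qquad u(x)=me_0x\quad\text{on }\partial\Omega .
\end{equation}
Other affine boundary data, or a surrounding elastic matrix, lead to the same results (Remark \ref{rem:bc}).

Without elasticity, the limit of $\epsilon^{-1}I_\epsilon$ is the perimeter functional of Modica and Mortola \cite{MM}. For two elastic wells, sharp interface limits were obtained by Conti and Schweizer \cite{CS} in the plane, and by Davoli and Friedrich \cite{DF} in higher dimensions with an anisotropic penalization. Stinson \cite{St} computed the $\Gamma$-limit of $\epsilon^{-1}(I_\epsilon-|\Omega|\min f)$ on planar star-shaped domains with a free boundary, assuming $\det e_0\le 0$. All these results concern an excess energy of order $\epsilon$, and in the elastic ones the limits are stress-free laminates with finite interfacial area. This requires compatible phases, that is, $e_0=a\odot\nu:=\frac12(a\otimes\nu+\nu\otimes a)$ for some $a,\nu$. The misfit of lithium iron phosphate has three nonzero principal values \cite{CB}, so it is not of this form. Moreover, under \eqref{adm} the number of interfaces diverges even for compatible phases.

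The mechanism in this regime was found by Kohn and M\"uller \cite{KM92,KM94} in a scalar model. Stripes of width $\epsilon^{1/3}$ branch towards the boundary, and the energy is of order $\epsilon^{2/3}$. Conti \cite{C00} proved local bounds and asymptotic self-similarity for that model (see also \cite{CDKZ}). Scaling laws have since been proved for many vectorial models, for example in \cite{CO,CC,CDMZ}, and recently on general domains by Conti and Misiats \cite{CM}. A scaling law fixes the energy only up to a constant factor. It therefore cannot select between competing patterns whose energies have the same order.

Sharper results are rare. Alberti and M\"uller \cite{AM} obtained a $\Gamma$-limit for one-dimensional multiscale energies. Otto and Viehmann \cite{OV} proved that the rescaled minimal energy of a branching ferromagnetic slab converges. Conti, Diermeier and Zwicknagl \cite{CDZ} derived a $\Gamma$-limit of the scalar model for vanishing volume fraction. Simon \cite{Si} described the macroscopic structure of branched cubic-to-tetragonal microstructures. To our knowledge, no $\Gamma$-limit at the branching scale has been identified for a vectorial elastic energy, and even the convergence of the rescaled minimal energy was not known.

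To state the results we need Khachaturyan's function \cite{Kh},
$$B(\xi):=\min_{a\in\R^n}|a\odot\xi-e_0|_\C^2\quad(\xi\neq0),\qquad \gamma:=\min B .$$
It is smooth, even and homogeneous of degree zero, and $\gamma=0$ exactly when the phases are compatible. We make two assumptions.
\begin{itemize}
\item[(H1)] On the unit sphere, $B$ is minimal exactly at $\pm\nu_1,\dots,\pm\nu_N$, where $\nu_1,\dots,\nu_N$ are linearly independent. For $\zeta\in\nu_k^\perp$ we have $B(\nu_k+\zeta)=\gamma+A_k(\zeta)+O(|\zeta|^3)$, with a positive definite quadratic form $A_k$.
\item[(H2)] $\omega-\gamma>2KT$, so that the coherent free energy $f_\gamma(c):=f(c)-\gamma c(1-c)$ has two minimizers $\mu_0<\mu_1=1-\mu_0$, and $\mu_0<m<\mu_1$.
\end{itemize}
Assumption (H2) says that $m$ lies in the coherent miscibility gap. Assumption (H1) is discussed in Remark \ref{rem:H1}; it includes the case $\det e_0<0$ of \cite{St}. Set
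$$W:=f_\gamma-\min f_\gamma,\quad \Phi(c):=2\int_{\mu_0}^c\sqrt W,\quad\sigma:=\Phi(\mu_1),\quad \alpha:=\mu_0-m<0<\beta:=\mu_1-m .$$
The rescaled excess energy is
\begin{equation}\label{J}
J_\epsilon:=\epsilon^{-2/3}\big(I_\epsilon-\bar I|\Omega|\big),\qquad \bar I:=\min f_\gamma+\gamma m(1-m).
\end{equation}

A \emph{zigzag} is a continuous function on a compact interval with finitely many affine pieces, each of slope $\alpha$ or $\beta$. Fix $k$, a bounded measurable set $E\subset\nu_k^\perp$ and $H>0$. A \emph{pattern on $E$ of height $H$} is a function $w\in H^1(\nu_k^\perp\times(0,H))$ such that $w(y,\cdot)$ is a zigzag for a.e.\ $y\in E$, and $w(y,\cdot)=0$ for a.e.\ $y\notin E$. Let $\NN_w(y)$ be the number of pieces, with $\NN_w=0$ outside $E$, and define
\begin{equation}\label{F}
\rho_w(y):=\frac1H\Big(\int_0^HA_k(\nabla_yw(y,s))\,ds+\sigma\NN_w(y)\Big),\qquad \F(w):=\int_{\nu_k^\perp}\rho_w\,dy .
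\end{equation}
A pattern is \emph{closed} if it vanishes at $s=0$ and $s=H$. The \emph{stripe energy} of $E$ is
$$\K_k(E):=\inf\{\F(w):\ H>0,\ w\text{ a closed pattern on $E$ of height }H\}\in[0,\infty].$$

A \emph{partition} is a family $S=(S_1,\dots,S_N)$ of disjoint Borel sets with union $\Omega$, up to null sets. Write $S_k(t):=\{y\in\nu_k^\perp:y+t\nu_k\in S_k\}$. The limit energy is
\begin{equation}\label{J0}
J_0[S]:=\sum_{k=1}^N\int_\R\K_k(S_k(t))\,dt .
\end{equation}
Finally, let $\tc:=c-m$, extended by zero to $\R^n$. Let $P_k$ be the orthogonal projection of $L^2(\R^n)$ that keeps the frequencies closer to the line $\R\nu_k$ than to the other lines $\R\nu_j$. We put
$$d(c,S):=\sum_{k=1}^N\|P_k\tc-\chi_{S_k}\tc\|_{L^2(\R^n)} .$$
Thus $d(c,S)$ is small when, in each $S_k$, the oscillations of $c$ are stripes with normal $\nu_k$.

\begin{thm}\label{main}
Assume (H1) and (H2). Then $J_\epsilon$ $\Gamma$-converges to $J_0$ in the following sense, along every sequence $\epsilon\to0$.
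\begin{enumerate}[label=(\roman*)]
\item If $(u_\epsilon,c_\epsilon)$ are admissible and $\sup_\epsilon J_\epsilon[u_\epsilon,c_\epsilon]<\infty$, then along a subsequence $d(c_\epsilon,S)\to0$ for a partition $S$.
\item If $(u_\epsilon,c_\epsilon)$ are admissible and $d(c_\epsilon,S)\to0$, then $\liminf J_\epsilon[u_\epsilon,c_\epsilon]\ge J_0[S]$.
\item For every partition $S$ there are admissible pairs $(u_\epsilon,c_\epsilon)$ with $d(c_\epsilon,S)\to0$ and $J_\epsilon[u_\epsilon,c_\epsilon]\to J_0[S]$.
\end{enumerate}
\end{thm}

The limit in (i) is unique, because $|\tc_\epsilon|$ stays away from zero outside a subset of $\Omega$ of vanishing measure. For minimizers we obtain the following. Recall that $\sigma^{-1}\int|\nabla\Phi(c)|$ is the diffuse area of the phase boundaries.

\begin{thm}\label{minthm}
Assume (H1) and (H2). Then $J_0$ attains its minimum, $0<\min J_0<\infty$, and
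$$\min I_\epsilon=\bar I|\Omega|+\epsilon^{2/3}\min J_0+o(\epsilon^{2/3}).$$
If $(u_\epsilon,c_\epsilon)$ are minimizers, then every subsequence has a further subsequence with $d(c_\epsilon,S)\to0$ for a minimizer $S$ of $J_0$. Moreover
$$\epsilon^{1/3}\int_\Omega|\nabla\Phi(c_\epsilon)|\,dx\longrightarrow\frac23\min J_0 .$$
\end{thm}

In the plane the limit is explicit. For $x\in S_k$, let $L_k(x)$ be the length of the largest open segment through $x$, orthogonal to $\nu_k$, that lies in $S_k$ up to a set of zero length. Put $L_k(x)=0$ if there is no such segment.

\begin{thm}\label{plane}
Let $n=2$, assume (H1) and (H2), and write $A_k(\zeta)=a_k|\zeta|^2$. There is a constant $\kappa\in(0,\infty)$, depending only on $\alpha$ and $\beta$, such that
$$J_0[S]=\kappa\,\sigma^{2/3}\sum_{k=1}^Na_k^{1/3}\int_{S_k}L_k(x)^{-2/3}\,dx .$$
\end{thm}

The constant $\kappa$ is the stripe energy of a unit interval in a normalized problem of Kohn--M\"uller type, and we do not compute it. We also do not treat traction-free particles, degenerate minima of $B$, or linearly dependent normals.

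Section \ref{sec:prelim} splits off the bulk energy and collects properties of $\K_k$. Section \ref{sec:comp} proves compactness, and Section \ref{sec:liminf} the liminf bound. Section \ref{sec:char} shows that a partition can be replaced by unions of small cells at almost no cost. Section \ref{sec:limsup} builds recovery sequences on such unions. Theorems \ref{minthm} and \ref{plane} are proved in Section \ref{sec:min}, which ends with two examples.

Several tools come from earlier work. The Fourier formula for the elastic energy is classical \cite{Kh,Ko}. Averaging over microscopic windows follows \cite{AM}, and the period doubling construction is that of \cite{KM92,KM94}. Mollifying with the derivative of the optimal profile is an idea of Poliakovsky \cite{Po}. The fact that one family of stripes is active at almost every point has an analogue in \cite{Si}. The main new step is Section \ref{sec:char}. A volume left without stripes costs $\epsilon^{-2/3}$ times its measure, so families supported on merely measurable sets must be made to fit together exactly. We achieve this with a cutting lemma for patterns, and with a rule that awards each cell to the only family that cannot be cut there cheaply.

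\section{Preliminaries}\label{sec:prelim}

Throughout, $p:=\epsilon^{1/3}$. The letter $C$ denotes constants that depend on the data and, in Sections \ref{sec:comp} and \ref{sec:liminf}, on the energy bound. The Fourier transform is unitary. When $k$ is fixed we drop it from the notation, and $\xi'$ is the component of $\xi$ orthogonal to $\nu=\nu_k$. Note that $|\alpha|,\beta\le1$ and $W(c)=W(1-c)$.

Complete $\nu_1,\dots,\nu_N$ to a basis $\nu_1,\dots,\nu_n$ of unit vectors, and let $b_1,\dots,b_n$ be the dual basis. The \emph{cells of side $\delta$} are the parallelepipeds
$$\{x:\ \delta i_j\le x\cdot\nu_j\le\delta(i_j+1)\text{ for }j=1,\dots,n\},\qquad i\in\mathbb Z^n .$$

\begin{prop}\label{split}
Let $(u,c)$ be admissible, and let $v:=u-me_0x$, extended by zero. Then
\begin{equation}\label{eq:split}
J_\epsilon[u,c]=p^{-2}\int_\Omega\big(W(c)+\epsilon^2|\nabla c|^2\big)dx+p^{-2}\mathcal R[v,\tc],
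\end{equation}
where
\begin{equation}\label{eq:R}
\mathcal R[v,\tc]:=\int_{\R^n}\big(|e(v)-\tc e_0|_\C^2-\gamma\tc^2\big)dx\ \ge\ \int_{\R^n}(B(\xi)-\gamma)\,|\hat\tc(\xi)|^2\,d\xi\ \ge\ 0 .
\end{equation}
\end{prop}
\begin{proof}
We have $f(c)+\gamma\tc^2=f_\gamma(c)+\gamma(1-2m)c+\gamma m^2$ in $\Omega$. The last two terms have mean $\gamma m(1-m)$, which gives \eqref{eq:split}. The inequality follows from Plancherel's theorem and $|i\hat v\odot\xi-\hat\tc\,e_0|_\C^2\ge B(\xi)|\hat\tc|^2$.
\end{proof}

\begin{remark}\label{rem:bc}
Since $\int e(v)=0$ and $\int\tc=0$, replacing $me_0x$ in \eqref{adm} by another affine map only adds a constant to $I_\epsilon$. One may also let $v$ range over all fields with $\nabla v\in L^2(\R^n)$ and integrate the elastic energy over $\R^n$. This models a particle in an infinite matrix with the same moduli and the mean lattice. All results are unchanged, since the lower bounds use $v$ only through \eqref{eq:R}, and our recovery sequences remain admissible.
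\end{remark}

\begin{prop}\label{algebra}
Let $\nu=\nu_k$, let $a$ attain the minimum in $B(\nu)$, and put $\Sigma:=\C(a\odot\nu-e_0)$. Then $\Sigma\nu=\Sigma a=0$, and for $\zeta\in\nu^\perp$
$$A_k(\zeta)=\min_{h\in\R^n}\mathcal A(\zeta,h),\qquad\mathcal A(\zeta,h):=2h\cdot\Sigma\zeta+|a\odot\zeta+h\odot\nu|^2_\C .$$
The minimizer $h(\zeta)$ is linear in $\zeta$.
\end{prop}
\begin{proof}
The pair $(a,\nu)$ minimizes $|a\odot\nu-e_0|_\C^2$ over $\R^n\times\R^n$. Varying $a$ and $\nu$ gives $\Sigma\nu=\Sigma a=0$. Hence
$$|(a+h)\odot(\nu+\zeta)-e_0|_\C^2=\gamma+2h\cdot\Sigma\zeta+|a\odot\zeta+h\odot\nu+h\odot\zeta|_\C^2 .$$
The minimizing $h$ is $O(|\zeta|)$, so the term $h\odot\zeta$ contributes only $O(|\zeta|^3)$. The last statement holds because $\mathcal A$ is a quadratic form that is strictly convex in $h$.
\end{proof}

\begin{remark}\label{rem:H1}
Let $n=2$, and let $\mathsf t$ be a unit vector orthogonal to $\nu$. The matrices $a\odot\nu$ form the orthogonal complement of $\mathsf t\otimes\mathsf t$, so
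$$B(\nu)=Y(\mathsf t)\,(e_0\mathsf t\cdot\mathsf t)^2,\qquad Y(\mathsf t):=\big(\C^{-1}(\mathsf t\otimes\mathsf t):(\mathsf t\otimes\mathsf t)\big)^{-1}.$$
Thus $B-\gamma$ is a nonnegative binary quartic form divided by a positive one. It follows that (H1) holds unless $B$ is constant or $B-\gamma$ has a zero of order four. If $\det e_0<0$, then $\gamma=0$, $N=2$ and $a_k=4|\det e_0|\,Y(\mathsf t_k)$.

In any dimension, (H1) holds with $N=2$ if $e_0=a\odot b$ with $a,b$ linearly independent. Indeed, $B(\nu)$ is then comparable to $|a-(a\cdot\nu)\nu|^2\,|b-(b\cdot\nu)\nu|^2$ on the unit sphere. For lithium iron phosphate, the minimum of $B$ is located numerically in \cite{CB} at the two $\{101\}$ directions. We have not checked its nondegeneracy.
\end{remark}

We will often force a zigzag to take given end values. Let $s_0<s_1$, and let $v_0,v_1\in\R$ satisfy $\alpha\le\frac{v_1-v_0}{s_1-s_0}\le\beta$. For $g:[s_0,s_1]\to\R$ define
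\begin{equation}\label{tent}
\begin{aligned}
\ell^+(s)&:=\min\{v_0+\beta(s-s_0),\,v_1+\alpha(s-s_1)\},\\
\ell^-(s)&:=\max\{v_0+\alpha(s-s_0),\,v_1+\beta(s-s_1)\},\qquad \mathcal T[g]:=\max\{\min\{g,\ell^+\},\ell^-\}.
\end{aligned}
\end{equation}
This operation has three properties.
\begin{itemize}
\item[(T1)] $\mathcal T[g]$ has end values $v_0,v_1$. If $g$ has these end values and $\alpha\le g'\le\beta$, then $\mathcal T[g]=g$.
\item[(T2)] If $g$ is a zigzag with $j$ pieces, then $\mathcal T[g]$ is a zigzag with at most $j+4$ pieces. Indeed, the difference of a zigzag and a line of slope $\alpha$ or $\beta$ is monotone, so each of the four lines adds at most one piece.
\item[(T3)] If $g,v_0,v_1$ are $H^1_{\rm loc}$ functions of a further variable $y$, then so is $\mathcal T[g]$. Almost everywhere, $\nabla_y\mathcal T[g]$ equals one of $\nabla_yg$, $\nabla v_0$, $\nabla v_1$.
\end{itemize}

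Let $\K^H(E)$ be the infimum of $\F$ over closed patterns on $E$ of height $H$. The \emph{amplitude} of a pattern is $\psi_w(y):=\big(\frac1H\int_0^Hw(y,s)^2ds\big)^{1/2}$.

\begin{lem}\label{basic}
\begin{enumerate}[label=(\roman*)]
\item Every pattern $w$ on $E$ of height $H$ satisfies $\K^H(E)\le\F(w)+4\sigma|E|/H$. Moreover $\K(E)\le\K^H(E)\le\K(E)+5\sigma|E|/H$.
\item $\K$ is translation invariant, and $\K(\theta E)=\theta^{\,n-5/3}\K(E)$ for $\theta>0$. Replacing $(A,\sigma)$ by $(\lambda_1A,\lambda_2\sigma)$ multiplies $\K$ by $\lambda_1^{1/3}\lambda_2^{2/3}$.
\item The amplitude belongs to $H^1(\nu^\perp)$, vanishes a.e.\ outside $E$, is positive a.e.\ in $E$, and satisfies
\begin{equation}\label{amp}
|\nabla\psi_w|^2+\chi_E/\psi_w\le C\rho_w .
\end{equation}
\item For a partition $S$, the functions $t\mapsto\K^H(S_k(t))$ and $t\mapsto\K(S_k(t))$ are Borel. Where they are finite, a minimizer for $\K^H(S_k(t))$ can be chosen as a Borel function of $t$ with values in $L^2$.
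\end{enumerate}
\end{lem}
\begin{proof}
(i) For the first claim, apply $\mathcal T$ on $[0,H]$ with $v_0=v_1=0$ and use (T1)--(T3). For the second, extend any closed pattern $w$ periodically and restrict it to $(s_0,s_0+H)$. The mean energy over $s_0$ is at most $\F(w)+\sigma|E|/H$. Now apply the first claim.

(ii) Use the patterns $\lambda w(y/\theta,s/\lambda)$, with $\lambda=\theta^{2/3}$ for the first formula, and with $\theta=1$, $\lambda^3=\lambda_2/\lambda_1$ for the second.

(iii) We have $|\nabla\psi_w|^2\le\frac1H\int|\nabla_yw|^2ds$. A piece of length $l$ contributes at least $l^3/C$ to $\int w^2ds$. By convexity, $H\psi_w^2\ge H^3/(C\NN_w^2)$ in $E$, that is, $1/\psi_w\le C\NN_w/H$.

(iv) Consider subsets $E$ of a fixed ball, with the metric $|E\triangle E'|$. Extend $\F$ by $+\infty$ to all $w\in L^2$ that are not closed patterns on $E$ of height $H$. Patterns of bounded energy are bounded in $H^1$, hence precompact in $L^2$. A uniform limit of zigzags with at most $j$ pieces is again such a zigzag. By Fatou's lemma in $y$, the functional is therefore lower semicontinuous in $(E,w)$. So $\K^H$ is attained when finite and is lower semicontinuous, and $\K=\lim_{H\to\infty}\K^H$ by (i). The pairs $(t,w)$ with $w$ a minimizer of finite energy form a Borel set with compact sections. Such a set admits a Borel selection \cite[Theorem 1]{BP}.
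\end{proof}

\section{Compactness}\label{sec:comp}

The idea is that $P_k\tc$ varies slowly along $\nu_k^\perp$. Locally, $\tc$ is then a sum of independent plane waves. Such a sum can take only two values only if all the waves but one are constant.

\begin{proof}[Proof of Theorem \ref{main}(i)]
We drop the index $\epsilon$ and write $c_k:=P_k\tc$, so that $\sum_kc_k=\tc$. Since $W(c)+\epsilon^2|\nabla c|^2\ge\epsilon|\nabla\Phi(c)|$, Proposition \ref{split} gives
\begin{equation}\label{apriori}
\int_\Omega W(c)\le Cp^2,\qquad\int_\Omega|\nabla\Phi(c)|\le\frac Cp,\qquad\int(B-\gamma)|\hat\tc|^2\le Cp^2 .
\end{equation}
By (H1), the frequencies kept by $P_k$ satisfy
\begin{equation}\label{coerc}
|\xi'|^2\le C|\xi|^2(B(\xi)-\gamma).
\end{equation}
Since $B>\gamma$ almost everywhere, the last bound in \eqref{apriori} shows that $\tc\rightharpoonup0$ in $L^2$. Hence $c_k\rightharpoonup0$.

\emph{Step 1: slow variation.} The function $\Phi(m+\tc)$ has total variation at most $C/p$ on $\R^n$. As $\Phi$ is a homeomorphism of $[0,1]$ onto its image, for every $\eta>0$ we have $|s-s'|^2\le\eta+C_\eta|\Phi(s)-\Phi(s')|$. Therefore
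$$\|\tc(\cdot+h)-\tc\|_{L^2}^2\le\varpi(|h|/p),$$
where $\varpi$ is nondecreasing, independent of $\epsilon$, and $\varpi(0+)=0$. Averaging over $|h|\le p/\Lambda$ and using Plancherel's theorem gives $\int_{\{|\xi|>\Lambda/p\}}|\hat\tc|^2\le C\varpi(1/\Lambda)$. For $h\in\nu_k^\perp$ we have $|e^{ih\cdot\xi}-1|\le|h||\xi'|$. By \eqref{apriori} and \eqref{coerc},
$$\|c_k(\cdot+h)-c_k\|_{L^2}^2\le C\varpi(1/\Lambda)+C|h|^2\Lambda^2 .$$
Choosing $\Lambda=|h|^{-1/2}$, we conclude that
\begin{equation}\label{slow}
\sup_\epsilon\|c_k(\cdot+h)-c_k\|_{L^2}\to0\qquad\text{as }h\to0,\ h\in\nu_k^\perp .
\end{equation}

\emph{Step 2: independence.} Along a subsequence, $(c_1,\dots,c_N)$ generates a Young measure $(\pi_x)_{x\in\Omega}$ on $\R^N$ (see \cite{Mu}). We claim that $\pi_x$ is the product of its marginals for a.e.\ $x$.

Let $\phi_k$ be bounded Lipschitz functions, put $g_k:=\phi_k(c_k)$, and let $\bar g_k$ be the weak$^*$ limit of $g_k$. Fix a cell $Q_0\subset\Omega$ and divide it into cells $Q$ of side $\delta$. In each $Q$, let $g_k^\delta$ be the mean of $g_k$ over the sections $Q\cap\{x\cdot\nu_k=t\}$. By \eqref{slow}, $\|g_k-g_k^\delta\|_{L^2(Q_0)}\to0$ as $\delta\to0$, uniformly in $\epsilon$. In $Q$, the function $g_k^\delta$ depends only on the coordinate $x\cdot\nu_k$. So by Fubini's theorem the mean of $\prod_kg_k^\delta$ over $Q$ is the product of the means of the $g_k$. Letting $\epsilon\to0$ and then $\delta\to0$, we find
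$$\int_{Q_0}\prod_kg_k\,dx\longrightarrow\int_{Q_0}\prod_k\bar g_k\,dx .$$
A countable family of functions $\phi_k$ gives the claim.

\emph{Step 3: the partition.} By \eqref{apriori}, $\pi_x$ is supported in $\{z:\sum_kz_k\in\{\alpha,\beta\}\}$. Hence the sum of the supports of its marginals lies in $\{\alpha,\beta\}$. The sum of two sets with at least two elements each has at least three elements. So at most one marginal is not a Dirac mass. All marginals have mean zero, and $0\notin\{\alpha,\beta\}$. So exactly one marginal is not a Dirac mass, and the others equal $\delta_0$. Let $S_k$ be the set where it is the $k$-th. This defines a partition.

On $S_k$ we have $c_j\to0$ in measure for $j\ne k$. Since the $c_j$ are bounded in $L^2$, it follows that $c_k-\tc\to0$ in $L^1(S_k)$. Using $|\tc|\le1$ and $\sum_k\|c_k\|_{L^2}^2=\|\tc\|_{L^2}^2$, we obtain
$$\sum_k\|c_k-\chi_{S_k}\tc\|_{L^2}^2=2\sum_k\int_{S_k}(\tc-c_k)\,\tc\,dx\to0 .\qedhere$$
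\end{proof}

\section{Liminf bound}\label{sec:liminf}

We include a weight $\lambda$, which is needed for Theorem \ref{minthm}. The case $\lambda=1$ gives Theorem \ref{main}(ii), by Proposition \ref{split} and the inequality $W+\epsilon^2|\nabla c|^2\ge\epsilon|\nabla\Phi(c)|$.

\begin{thm}\label{liminf}
Let $(u_\epsilon,c_\epsilon)$ be admissible, with $\sup_\epsilon J_\epsilon[u_\epsilon,c_\epsilon]<\infty$ and $d(c_\epsilon,S)\to0$. Then for every $\lambda>0$
$$\liminf_{\epsilon\to0}\Big(\lambda p\int_\Omega|\nabla\Phi(c_\epsilon)|\,dx+p^{-2}\mathcal R[v_\epsilon,\tc_\epsilon]\Big)\ge\lambda^{2/3}J_0[S].$$
\end{thm}
\begin{proof}
Pass to a subsequence that realizes the liminf, and fix $H>0$.

\emph{Step 1: scalar potentials.} Define $V_k$ by $\hat V_k:=\hat\tc/(i\xi\cdot\nu_k)$ on the cone $\{|\xi'|\le\sqrt p\,|\xi\cdot\nu_k|\}$, and $\hat V_k:=0$ elsewhere. Since $\hat\tc$ is smooth and $\hat\tc(0)=0$, we have $V_k\in H^1(\R^n)$. For small $p$ this cone consists of frequencies kept by $P_k$. By \eqref{apriori} and \eqref{coerc}, $\|P_k\tc-\partial_{\nu_k}V_k\|_{L^2}^2\le Cp$. Hence
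\begin{equation}\label{pot1}
\partial_{\nu_k}V_k-\chi_{S_k}\tc\to0\quad\text{in }L^2(\R^n).
\end{equation}
On the cone, $B(\xi)-\gamma=(1+O(\sqrt p))A_k(\xi')/(\xi\cdot\nu_k)^2$. The cones are disjoint, so \eqref{eq:R} gives
\begin{equation}\label{pot2}
\sum_k\int_{\R^n}A_k(\nabla_yV_k)\,dx\le(1+o(1))\,\mathcal R[v,\tc],
\end{equation}
where $\nabla_y$ is the gradient along $\nu_k^\perp$.

\emph{Step 2: windows.} Choose compact sets $G_k^j\subset S_k$, increasing in $j$, with $|S_k\setminus G_k^j|\to0$. Let $j=j(\epsilon)\to\infty$ so slowly that the sets $G_k^{j}+[0,pH]\nu_k$, $k=1,\dots,N$, are disjoint and contained in $\Omega$. For $t\in\R$, $y\in\nu_k^\perp$ and $s\in(0,H)$ put
$$c^t_\epsilon(y,s):=\tc\big(y+(t+ps)\nu_k\big).$$
Let $w^t_\epsilon(y,s)$ be $p^{-1}V_k(y+(t+ps)\nu_k)$ minus its mean over $s\in(0,H)$. Define
$$g_{k,\epsilon}(t):=\frac1H\int_{\nu_k^\perp}\!\int_0^HA_k(\nabla_yw^t_\epsilon)\,ds\,dy+\frac\lambda H\int_{G_k^j(t)}\!\int_0^H|\partial_s\Phi(m+c^t_\epsilon)|\,ds\,dy .$$
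Subtracting the mean does not increase the first term. By Fubini's theorem, \eqref{pot2} and the choice of $j$,
\begin{equation}\label{windows}
\sum_k\int_\R g_{k,\epsilon}(t)\,dt\le(1+o(1))\,p^{-2}\mathcal R[v,\tc]+\lambda p\int_\Omega|\nabla\Phi(c)|\,dx .
\end{equation}
Next, consider
\begin{equation}\label{err}
\int_{\nu_k^\perp}\!\int_0^H|\partial_sw^t_\epsilon-\chi_{S_k(t)}c^t_\epsilon|^2\,ds\,dy+\int_{S_k(t)}\!\int_0^HW(m+c^t_\epsilon)\,ds\,dy .
\end{equation}
Its integral over $t$ tends to zero, by \eqref{pot1}, \eqref{apriori} and the continuity in $L^1$ of the translations of $\chi_{S_k}$. After passing to a subsequence, \eqref{err} tends to zero for a.e.\ $t$ and every $k$.

\emph{Step 3: the limit in one window.} Fix $k$ and such a $t$. Assume also that $E:=S_k(t)$ is exhausted by the sets $G^j_k(t)$ up to a null set, which holds for a.e.\ $t$. Suppose that $\liminf g_{k,\epsilon}(t)<\infty$, and take a subsequence that realizes it.

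The functions $w^t_\epsilon$ are bounded in $H^1(\nu_k^\perp\times(0,H))$, by \eqref{err} and Poincar\'e's inequality in $s$. So we may assume that they converge weakly, and in $L^2_{\rm loc}$, to some $w$. Outside $E$ we have $\partial_sw=0$, and $w$ has mean zero in $s$. Hence $w=0$ there.

After a further extraction, the following hold for a.e.\ $y\in E$: $w^t_\epsilon(y,\cdot)\to w(y,\cdot)$ and $(\partial_sw^t_\epsilon-c^t_\epsilon)(y,\cdot)\to0$ in $L^2(0,H)$, and $W(m+c^t_\epsilon(y,\cdot))\to0$ in $L^1(0,H)$. By Fatou's lemma, the liminf of $\int_0^H|\partial_s\Phi(m+c^t_\epsilon)|\,ds$ is finite for a.e.\ $y\in E$. For such $y$, Helly's theorem gives a subsequence that realizes this liminf and along which $c^t_\epsilon(y,\cdot)$ converges a.e. The limit takes values in $\{\alpha,\beta\}$ and equals $\partial_sw(y,\cdot)$. Thus $w(y,\cdot)$ is a zigzag, and
$$\sigma(\NN_w(y)-1)\le\liminf_{\epsilon\to0}\int_0^H|\partial_s\Phi(m+c^t_\epsilon)|\,ds .$$
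So $w$ is a pattern on $E$. Fatou's lemma in $y$, weak lower semicontinuity, and Lemma \ref{basic}(i),(ii) with $\lambda\sigma$ in place of $\sigma$ give
$$\liminf_{\epsilon\to0}g_{k,\epsilon}(t)\ge\lambda^{2/3}\K_k(S_k(t))-5\lambda\sigma|S_k(t)|/H .$$
Integrate in $t$, use Fatou's lemma and \eqref{windows}, and let $H\to\infty$.
\end{proof}

\section{Characterization of the stripe energy}\label{sec:char}

The following theorem shows that $J_0$ can be computed on unions of cells.

\begin{thm}\label{cells}
Let $S$ be a partition with $J_0[S]<\infty$, and let $H>0$. For $M\in\mathbb N$ put $\tau:=H/M$ and $\delta:=\tau^{3/2}$. There are sets $S_1',\dots,S_N'$, each a union of cells of side $\delta$ that meet $\Omega$, with no cell used twice, such that as $M\to\infty$
\begin{equation}\label{cells1}
\sum_k|S_k\triangle S_k'|=o(\tau),
\end{equation}
\begin{equation}\label{cells2}
\limsup_{M\to\infty}\sum_k\int_\R\K_k(S_k'(t))\,dt\le J_0[S]+\frac{10\sigma|\Omega|}H .
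\end{equation}
\end{thm}

The proof has three steps.
\begin{itemize}
\item[\textbf{Step I}] We construct a standard branching pattern on an open set.
\item[\textbf{Step II}] We glue an arbitrary pattern to the standard one.
\item[\textbf{Step III}] We assign the cells, and check that the gluing costs $o(1)$.
\end{itemize}

\subsection*{Proof of Step I}

For $h>0$ let $z_h$ be the $h$-periodic function that equals $\min\{\beta s,\alpha(s-h)\}$ on $[0,h]$. It is the largest function with slopes in $[\alpha,\beta]$ that vanishes on $h\mathbb Z$. Hence $0\le z_{h/2}\le z_h\le h$.

\begin{lem}\label{branch}
Let $E'\subset\nu^\perp$ be bounded and open. Put $r:=\dist(\cdot,\nu^\perp\setminus E')$ and assume that $\int_{E'}r^{-2/3}<\infty$. For every $\tau>0$ there is a closed pattern $z$ on $E'$ of height $\tau$ such that $z(y,\cdot)=z_\tau$ where $r(y)\ge\tau^{3/2}$, and
$$\rho_z\le C\max\{\tau^{-1},r^{-2/3}\}\quad\text{in }E' .$$
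In particular, $\K(E')\le C\int_{E'}r^{-2/3}$.
\end{lem}
\begin{proof}
Put $z:=z_\tau$ where $r\ge\tau^{3/2}$. For $h=2^{-i}\tau$ with $i\ge0$, and for $(h/2)^{3/2}\le r(y)\le h^{3/2}$, put
$$z(y,s):=\min\{z_h(s),\ z_{h/2}(s)+h\vartheta(y)\},\qquad\vartheta:=\frac{r-(h/2)^{3/2}}{h^{3/2}-(h/2)^{3/2}} .$$
This equals $z_{h/2}$ when $\vartheta=0$ and $z_h$ when $\vartheta=1$, so the definitions match. We have $|\nabla_yz|^2\le C/h$, and $z(y,\cdot)$ has at most six pieces in each period of length $h$. This gives the bound on $\rho_z$. Since $0\le z\le Cr^{2/3}$, the extension of $z$ by zero is continuous and belongs to $H^1$. For the last claim, take $\tau^{3/2}\ge\sup r$.
\end{proof}

\subsection*{Proof of Step II}

Multiplying a pattern by a cutoff function destroys the condition on its slopes. We restore the condition on a grid of spacing $\tau$, in a way that leaves the pattern unchanged where the cutoff equals one.

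\begin{lem}\label{cut}
Let $w$ be a closed pattern on $E$ of height $H$, with amplitude $\psi$. Let $E'$ and $r$ be as in Lemma \ref{branch}, and let $\tau=H/M$ with $M\in\mathbb N$. Let $\eta\in H^1(\nu^\perp;[0,1])$ vanish a.e.\ outside $E\cap\{r>\tau^{3/2}\}$. Then
\begin{align*}
\K(E')\le\F(w)+\frac{5\sigma|E'|}H&+C\int_{\{0<\eta<1\}}\Big(\rho_w+(\psi^2+\tau^2)|\nabla\eta|^2\Big)dy\\
&+C\int_{E'\cap\{\eta<1\}}\max\{\tau^{-1},r^{-2/3}\}\,dy,
\end{align*}
where $C$ depends only on $A$, $\sigma$, $\alpha$ and $\beta$.
\end{lem}
\begin{proof}
Extend $w$ periodically in $s$. For $s_0\in(0,\tau)$ put $s_j:=s_0+j\tau$ and $w_j:=w(\cdot,s_j)$. By averaging over $s_0$, we can choose it so that every $w_j$ lies in $H^1(\nu^\perp)$ and
\begin{equation}\label{offset}
\frac1M\sum_{j=0}^{M-1}\int_{\{0<\eta<1\}}\big(|\nabla w_j|^2+w_j^2|\nabla\eta|^2\big)dy\le\int_{\{0<\eta<1\}}\big(C\rho_w+\psi^2|\nabla\eta|^2\big)dy .
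\end{equation}
On $[s_j,s_{j+1}]$ use the operation \eqref{tent} with the end values $\eta w_j$ and $\eta w_{j+1}$. These are allowed, because $\eta[\alpha,\beta]\subset[\alpha,\beta]$. Define there
$$\tilde w:=\mathcal T[g_j],\qquad g_j:=w+(1-\eta)(2\tau-w_j).$$
By (T1) the definitions agree at the points $s_j$. So by (T3), $\tilde w\in H^1_{\rm loc}(\nu^\perp\times[s_0,s_0+H])$. There are three cases.
\begin{itemize}
\item If $\eta(y)=1$, then $g_j=w$, and $\tilde w=w$ by (T1). It has at most $\NN_w+1$ pieces on $[s_0,s_0+H]$.
\item If $\eta(y)=0$, then $g_j\ge\tau$, because $|\partial_sw|\le1$. Since $\ell^+=z_\tau(\cdot-s_0)\le\tau$, we get $\tilde w=z_\tau(\cdot-s_0)$.
\item If $0<\eta(y)<1$, then $y\in E$, and each $g_j$ is a zigzag. By (T2), $\tilde w$ is a zigzag with at most $\NN_w+5M$ pieces. By (T3), on $[s_j,s_{j+1}]$
$$|\nabla_y\tilde w|\le|\nabla_yw|+2\tau|\nabla\eta|+\sum_{i=j}^{j+1}\big(|\nabla w_i|+|w_i||\nabla\eta|\big).$$
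\end{itemize}
Let $z$ be the pattern of Lemma \ref{branch}, extended periodically, and put
$$\hat w(y,s):=\tilde w(y,s)-z_\tau(s-s_0)+z(y,s-s_0),\qquad s\in(s_0,s_0+H).$$
Where $\eta=0$ we have $\hat w=z(y,s-s_0)$. Where $\eta>0$ we have $r>\tau^{3/2}$, and so $\hat w=\tilde w$. Thus $\hat w$ is a pattern on $E'$ of height $H$.

Two $H^1$ functions have the same gradient a.e.\ on the set where they agree. So $\rho_{\hat w}\le\rho_w+\sigma/H$ on $\{\eta=1\}$, and $\rho_{\hat w}\le\rho_z$ on $\{\eta=0\}$. On the remaining set we use the third case, \eqref{offset} and $M/H=\tau^{-1}$. Lemma \ref{basic}(i), applied to $\hat w$, completes the proof.
\end{proof}

\subsection*{Proof of Step III}

\begin{proof}[Proof of Theorem \ref{cells}]
\emph{1. Assigning the cells.} Let $Q$ be a cell of side $\delta$. For $j\ne k$ with $j\le n$, let $\phi_{kj}(t,t')$ be the fraction of the section $Q\cap\{x\cdot\nu_k=t,\ x\cdot\nu_j=t'\}$ that lies in $S_k$. If $n=2$ the section is a point, and $\phi_{kj}\in\{0,1\}$. We say that \emph{$k$ claims $Q$} if the following holds for a set of $t$ of positive measure:
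$$\phi_{kj}(t,t')>\tfrac12\quad\text{for all $j\ne k$ and almost all $t'$ in the range of $x\cdot\nu_j$ on $Q$}.$$
Suppose that both $k$ and $j$ claim $Q$. Then $\phi_{kj}(t,t')>\frac12$ and $\phi_{jk}(t',t)>\frac12$ for a set of $(t,t')$ of positive measure. This is impossible, since $S_k$ and $S_j$ are disjoint. So each cell is claimed at most once, and a claimed cell meets $\Omega$. Let $S_k'$ be the union of the cells claimed by $k$.

\emph{2. A Poincar\'e inequality near the other cells.} Fix $k$. For $t\notin\delta\mathbb Z$, let $E'$ be the interior of $S'_k(t)$, and let $r$ be as in Lemma \ref{branch}. Put $Z(t):=\{y\in\nu_k^\perp:r(y)<C_0\delta\}$, where $C_0$ is $2$ plus the diameter of a cell of side one. We claim that for a.e.\ $t$
\begin{equation}\label{poinc}
\int_{Z(t)}g^2\,dy\le C\delta^2\int_{Z(t)}|\nabla g|^2\,dy\quad\text{for all $g\in H^1(\nu_k^\perp)$ with $g=0$ a.e.\ outside $S_k(t)$.}
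\end{equation}
The set $Z(t)$ is the union of the $C_0\delta$-neighbourhoods $\hat Q$ of the sections $Q(t)$ of the cells not claimed by $k$. These neighbourhoods are convex and have bounded overlap, so it suffices to prove \eqref{poinc} on each $\hat Q$.

Rescale to $\delta=1$, and let $\bar g$ be the mean of $g$ over $\hat Q$. The trace and Poincar\'e inequalities show that, for each $j\ne k$ and a.e.\ $t'$, the mean of $|g-\bar g|^2$ over the section defining $\phi_{kj}(t,t')$ is at most $C\int_{\hat Q}|\nabla g|^2$. As $Q$ is not claimed by $k$, for a.e.\ $t$ there are an index $j$ and a set of $t'$ of positive measure for which $g$ vanishes on at least half of this section. Hence $\bar g^2\le C\int_{\hat Q}|\nabla g|^2$, and \eqref{poinc} follows.

\emph{3. The exceptional set is small.} By Lemma \ref{basic}(iv), choose minimizers $w_t$ for $\K^H_k(S_k(t))$, measurably in $t$. Regard their densities and amplitudes as functions $\rho,\psi$ of $x=y+t\nu_k$. They do not depend on $M$, they vanish outside $S_k$, and by Lemma \ref{basic}(i)
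\begin{equation}\label{total}
\int\rho\,dx\le\int_\R\K_k(S_k(t))\,dt+\frac{5\sigma|S_k|}H<\infty .
\end{equation}
Let $Z$ be the set with sections $Z(t)$, and put
$$Y_k:=S_k\cap\big(Z\cup\{\psi<\tau\}\big).$$
By \eqref{amp}, $|S_k\cap\{\psi<\tau\}|\le C\tau\int_{\{\psi<\tau\}}\rho$. Now apply \eqref{poinc} to $g=\min\{1,\psi/\tau\}$, and use $\delta^2=\tau^3$ and \eqref{amp}. This gives
$$|Z\cap\{\psi\ge\tau\}|\le C\delta^2\tau^{-2}\int_{\{\psi<\tau\}}|\nabla_y\psi|^2\,dx\le C\tau\int_{\{\psi<\tau\}}\rho\,dx .$$
Since $\psi>0$ a.e.\ in $S_k$, the last integral tends to zero with $\tau$. Therefore
\begin{equation}\label{Y}
|Y_k|=o(\tau),\qquad\int_{Y_k}\rho\,dx=o(1).
\end{equation}
Up to null sets we have $S_k\setminus S_k'\subset Y_k$ and $(S_k'\cap\Omega)\setminus S_k\subset\bigcup_{j\ne k}(S_j\setminus S_j')$. Also $|S_k'\setminus\Omega|\le C\delta=o(\tau)$, because $\partial\Omega$ is Lipschitz. This proves \eqref{cells1}.

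\emph{4. The energy.} Apply Lemma \ref{cut} to $w_t$ and $E'$, with
$$\eta:=\min\{1,(r/\delta-1)_+\}\cdot\min\{1,\psi/\tau\}.$$
Then $\{0<\eta<1\}\subset Y_k(t)$, and
$$(\psi^2+\tau^2)|\nabla\eta|^2\le4\delta^{-2}\psi^2\chi_{Z(t)}+4|\nabla\psi|^2\chi_{\{\psi<\tau\}} .$$
By \eqref{poinc} with $g=\psi$, and by \eqref{amp}, the first integral in Lemma \ref{cut} is at most $C\int_{Y_k(t)}\rho\,dy$.

For the second integral, note that $\max\{\tau^{-1},r^{-2/3}\}=\tau^{-1}$ where $r\ge\delta$. Each section $Q(t)\subset S_k'(t)$ that meets $\{r<\delta\}$ lies in $Z(t)$ and satisfies $\int_{Q(t)}r^{-2/3}\le C\tau^{-1}|Q(t)|$. So the second integral is at most
$$C\tau^{-1}\big|E'\cap(Z(t)\cup\{\psi<\tau\})\big|\le C\tau^{-1}\big(|Y_k(t)|+|S_k'(t)\setminus S_k(t)|\big).$$
Integrating in $t$, we obtain
$$\int_\R\K_k(S_k'(t))\,dt\le\int\rho\,dx+\frac{5\sigma|S_k'|}H+C\int_{Y_k}\rho\,dx+C\,\frac{|Y_k|+|S_k'\setminus S_k|}\tau .$$
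Now \eqref{cells2} follows from \eqref{total}, \eqref{Y} and \eqref{cells1}.
\end{proof}

\section{Limsup bound}\label{sec:limsup}

The construction has three parts.
\begin{itemize}
\item On a cylinder we turn a pattern into a displacement and a concentration.
\item We fill any open set with Whitney cells, at a cost that is small for thin sets.
\item We shrink the sets of Theorem \ref{cells} into $\Omega$, use the first part on them, and use the second on what is left.
\end{itemize}

A \emph{pair in $D$} consists of $v\in H^1(\R^n;\R^n)$ and $\tc\in H^1(\R^n;[\alpha,\beta])$, both vanishing a.e.\ outside $D$, with $\int\tc=0$. Its energy is
$$J_\epsilon[v,\tc;D]:=p^{-2}\int_D\Big(W(m+\tc)+\epsilon^2|\nabla\tc|^2+|e(v)-\tc e_0|_\C^2-\gamma\tc^2\Big)dx .$$
Pairs in disjoint sets can be added, and their energies add. A \emph{block} for the index $k$ is a set
$$D=\{y+tb_k:\ y\in E,\ t_0<t<t_0+l\},\qquad E\subset\nu_k^\perp\text{ bounded and open}.$$
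Its sections $D(t)$ are translates of $E$.

\begin{lem}\label{block}
If $D$ is a block with $\K_k(E)<\infty$, then there are pairs $(v_\epsilon,\tc_\epsilon)$ in $D$ with
$$\limsup_{\epsilon\to0}J_\epsilon[v_\epsilon,\tc_\epsilon;D]\le l\,\K_k(E),\qquad\|\tc_\epsilon-P_k\tc_\epsilon\|_{L^2}\to0 .$$
\end{lem}
\begin{proof}
Let $w$ be a closed pattern on $E$ of height $H$ with $\F(w)<\infty$. By a diagonal argument, it suffices to construct pairs whose limiting energy is arbitrarily close to $l\F(w)$ or smaller. We use the coordinates $x=y+tb$, where $b=b_k$. In them $dx=dy\,dt$ and
\begin{equation}\label{grad}
\nabla V=\partial_tV\,\nu+\nabla_yV-(b\cdot\nabla_yV)\,\nu .
\end{equation}

\emph{Step 1: the construction.} Extend $w$ by $w(y,2H-s):=-w(y,s)$, and then with period $2H$. The slopes are unchanged, and $w$ now has mean zero in $s$.

The solution of $\varphi'=\sqrt{W(m+\varphi)}$ that joins $\alpha$ to $\beta$ has energy $\sigma$. As $W(c)=W(1-c)$, its derivative is even after a translation. So, given $\sigma'>\sigma$, there is an even function $q\in C_c^\infty(-L,L)$, with $q\ge0$ and $\int q=1$, such that
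$$\int_\R\big(W(m+\varphi)+|\varphi'|^2\big)ds\le\sigma'\qquad\text{for }\varphi(s):=\alpha+(\beta-\alpha)\int_{-\infty}^sq .$$
Put $q_\epsilon(t):=\epsilon^{-1}q(t/\epsilon)$. Also fix $\phi\in C_c^\infty(E\times(0,2H);\R^n)$, extended periodically in $s$.

Choose $M_\epsilon\in\mathbb N$ and $p'$ with $2HM_\epsilon p'=l-2L\epsilon$ and $p'/p\to1$. Write $s=(t-t_0-L\epsilon)/p'$. For $0<s<2HM_\epsilon$ put
$$V^0(y,t):=p'w(y,s),\qquad U(y,t):=p'^2\phi(y,s),$$
and put $V^0=0$, $U=0$ for all other $t$. With $a$ as in Proposition \ref{algebra}, and convolution in $t$ only, define
$$V:=V^0*q_\epsilon,\qquad\tc:=\partial_tV,\qquad v:=aV+U .$$
This is a pair in $D$.

The mollification length in the variable $s$ is $L\epsilon/p'$, which tends to zero. Continuity of translations in $L^2$ on one period therefore gives
$$\sup_{|h|\le L\epsilon}\|\nabla_yV^0(\cdot,\cdot+h)-\nabla_yV^0\|_{L^2}=o(p).$$
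Since $\int q=1$ and $\int q'=0$, it follows that
\begin{equation}\label{moll}
\|\nabla_yV-\nabla_yV^0\|_{L^2}=o(p),\qquad\epsilon\|\nabla_y\tc\|_{L^2}=o(p).
\end{equation}

\emph{Step 2: the chemical energy.} Fix $y\in E$. The function $\partial_tV^0(y,\cdot)$ has at most $2M_\epsilon\NN_w(y)$ jumps between $\alpha$ and $\beta$, and two jumps at the ends. Here $\NN_w$ refers to the interval $(0,H)$.

The integrand $W(m+\tc)+\epsilon^2|\partial_t\tc|^2$ is bounded, and for $t_0<t<t_0+l$ it vanishes at distance more than $L\epsilon$ from the jumps. So its integral in $t$ is at most $C_q\epsilon M_\epsilon\NN_w(y)$. When $\epsilon$ is so small that the jumps are more than $2L\epsilon$ apart, the integral is at most $2M_\epsilon\NN_w(y)\epsilon\sigma'+C_q\epsilon$. Here the evenness of $q$ ensures that upward and downward jumps cost the same.

We have $2M_\epsilon\epsilon p^{-2}\to l/H$. Dominated convergence in $y$, together with \eqref{grad} and \eqref{moll}, gives
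$$\limsup_{\epsilon\to0}\,p^{-2}\int_D\big(W(m+\tc)+\epsilon^2|\nabla\tc|^2\big)dx\le\frac{l\sigma'}H\int_E\NN_w\,dy .$$

\emph{Step 3: the elastic energy.} Put $h:=\partial_tU-(b\cdot\nabla_yV)a$. By \eqref{grad} and $|\nabla_yU|\le C_\phi p^2$,
$$e(v)-\tc e_0=\tc\,(a\odot\nu-e_0)+a\odot\nabla_yV+h\odot\nu+O(p^2).$$
Since $\Sigma\nu=\Sigma a=0$, the only cross term that survives on squaring is $2\tc\,\Sigma:\nabla_yU$. Two integrations by parts, and $\Sigma a=0$ again, give
$$\int\partial_tV\,\Sigma:\nabla_yU\,dx=\int\partial_tU\cdot\Sigma\nabla_yV\,dx=\int h\cdot\Sigma\nabla_yV\,dx .$$
Hence $\mathcal R[v,\tc]=\int\mathcal A(\nabla_yV,h)\,dx+O(p^3)$. By \eqref{moll},
$$p^{-2}\mathcal R[v,\tc]\to\frac l{2H}\int_E\int_0^{2H}\mathcal A\big(\nabla_yw,\ \partial_s\phi-(b\cdot\nabla_yw)a\big)\,ds\,dy .$$
The field $h(\nabla_yw)+(b\cdot\nabla_yw)a$, with $h(\cdot)$ the minimizer in Proposition \ref{algebra}, is linear in $\nabla_yw$. So it has mean zero in $s$, and it can be approximated in $L^2(E\times(0,2H))$ by fields $\partial_s\phi$. The limit above can thus be made arbitrarily close to $\frac lH\int_E\int_0^HA_k(\nabla_yw)$. Letting $\sigma'\downarrow\sigma$ proves the energy bound.

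Finally, the frequencies not kept by $P_k$ satisfy $|\xi|\le C|\xi'|$. Since $\hat\tc=i(b\cdot\xi)\hat V$, we get $\|\tc-P_k\tc\|_{L^2}\le C\|\nabla_yV\|_{L^2}\to0$.
\end{proof}

\begin{lem}\label{fill}
For every bounded open set $O\subset\R^n$ and every $\epsilon>0$, there is a pair in $O$ with compact support in $O$ and
$$J_\epsilon[v,\tc;O]\le C\int_O\dist(x,\partial O)^{-2/3}\,dx .$$
\end{lem}
\begin{proof}
The interior $Q$ of a cell of side one is a block for $k=1$, and its stripe energy is finite by Lemma \ref{branch}. By Lemma \ref{block} there is $\epsilon_0>0$ such that, for every $\epsilon\le\epsilon_0$, some pair in $Q$ has energy at most $C$. For $\epsilon>\epsilon_0$ the zero pair has energy $\epsilon^{-2/3}W(m)|Q|\le C$. Rescaling gives
$$J_\epsilon\big[\delta v(\cdot/\delta),\tc(\cdot/\delta);\delta Q\big]=\delta^{\,n-2/3}J_{\epsilon/\delta}[v,\tc;Q].$$
So every cell of side $\delta$ carries a pair of energy at most $C\delta^{\,n-2/3}$, and this pair is zero if $\delta<\epsilon/\epsilon_0$. Sum these pairs over a Whitney decomposition of $O$ into dyadic cells. Only finitely many of them are nonzero.
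\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
If $J_0[S]=\infty$, take $c_\epsilon=m$ and $u_\epsilon=me_0x$. Assume therefore that $J_0[S]<\infty$. After a translation, $\Omega$ is star-shaped with respect to a ball $B_{r_0}$ centred at the origin. Then $\theta\Omega+(1-\theta)B_{r_0}\subset\Omega$ for $\theta\in(0,1)$.

Fix $H$ and a large $M$, and let $S_k'$ be given by Theorem \ref{cells}. Put $\theta:=1-C_1\delta$, where $C_1r_0$ is twice the diameter of a cell of side one. Then the sets $\theta S_k'$ are compactly contained in $\Omega$. Let
$$O:=\Omega\setminus\bigcup_k\theta S_k' .$$
Up to a null set, each $\theta S_k'$ is a finite union of disjoint blocks, one in each slab of the grid. Use Lemma \ref{block} on these blocks and Lemma \ref{fill} on $O$, and add the resulting pairs. The sum $(v_\epsilon,\tc_\epsilon)$ has compact support in $\Omega$, so $u_\epsilon:=me_0x+v_\epsilon$ and $c_\epsilon:=m+\tc_\epsilon$ are admissible. By Lemma \ref{basic}(ii),
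\begin{align}
\limsup_{\epsilon\to0}J_\epsilon[u_\epsilon,c_\epsilon]&\le\theta^{\,n-2/3}\sum_k\int_\R\K_k(S_k'(t))\,dt+C\int_O\dist(x,\partial O)^{-2/3}dx,\label{up1}\\
\limsup_{\epsilon\to0}d(c_\epsilon,S)&\le C|O|^{1/2}+C\sum_k|S_k\triangle\theta S_k'|^{1/2}.\label{up2}
\end{align}
By \eqref{cells1}, the right side of \eqref{up2} tends to zero as $M\to\infty$.

We show that the last integral in \eqref{up1} also tends to zero. The boundary of $O$ is contained in the union of $\partial\Omega$ and the faces of the cells $\theta Q$. If $\theta Q$ meets $O$, then $Q$ belongs to no $S_k'$. Such a cell $Q$ either lies in $\Omega$, or lies within distance $C\delta$ of $\partial\Omega$. By \eqref{cells1} there are $o(\tau\delta^{-n})$ cells of the first kind, and there are at most $C\delta^{1-n}$ of the second kind. Since $\tau=\delta^{2/3}$,
$$\int_O\dist(x,\partial O)^{-2/3}dx\le\int_O\dist(x,\partial\Omega)^{-2/3}dx+C\delta^{\,n-2/3}\big(o(\delta^{2/3-n})+\delta^{1-n}\big).$$
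The right side tends to zero, because $|O|\to0$ and $\dist(\cdot,\partial\Omega)^{-2/3}$ is integrable on a Lipschitz domain.

Let $M\to\infty$ and then $H\to\infty$, using \eqref{cells2}. A diagonal argument gives admissible pairs with $d(c_\epsilon,S)\to0$ and $\limsup J_\epsilon\le J_0[S]$. Part (ii) gives the reverse inequality.
\end{proof}

\section{Minimizers and the planar case}\label{sec:min}

\begin{proof}[Proof of Theorem \ref{minthm}]
Minimizers of $I_\epsilon$ exist by the direct method. By Lemma \ref{branch}, the partition with $S_1=\Omega$ has energy at most $C\int_\Omega\dist(x,\partial\Omega)^{-2/3}<\infty$. Theorem \ref{main} now implies, in the usual way, that $J_0$ has a minimizer, that $\min J_\epsilon\to\min J_0$, and that minimizers converge as stated.

By \eqref{amp} and Poincar\'e's inequality in a fixed ball, every pattern on $E=S_k(t)$ satisfies $C\F(w)\ge\int_E(\psi_w^2+\psi_w^{-1})\ge|E|$. Hence $\min J_0>0$.

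For the last claim, take any subsequence of minimizers along which $d(c_\epsilon,S)\to0$ and the limits
$$X:=\lim p\int_\Omega|\nabla\Phi(c_\epsilon)|\,dx,\qquad X':=\lim p^{-2}\mathcal R[v_\epsilon,\tc_\epsilon]$$
exist. Proposition \ref{split} gives $X+X'\le\min J_0$. Theorem \ref{liminf} gives $\lambda X+X'\ge\lambda^{2/3}\min J_0$ for all $\lambda>0$. So equality holds at $\lambda=1$, and the two sides have the same derivative there. This is $X=\frac23\min J_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
Identify $\nu_k^\perp$ with $\R$. Let $\kappa$ be the value of $\K((0,1))$ when $A(\zeta)=\zeta^2$ and $\sigma=1$. It is finite by Lemma \ref{branch}, and positive by the argument above. By Lemma \ref{basic}(ii), every bounded interval $I$ satisfies
$$\K_k(I)=\kappa\,\sigma^{2/3}a_k^{1/3}|I|^{1/3}.$$
For a bounded measurable set $E$, let $E^\circ$ be the union of all open intervals $I$ with $|I\setminus E|=0$. Let $I_i$ be its components.

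If $w$ is a closed pattern on $E$, then $\psi_w$ has a continuous representative. The open set $\{\psi_w>0\}$ equals $E$ up to a null set, so it is contained in $E^\circ$. Hence $|E\setminus E^\circ|=0$, and $w$ vanishes at the endpoints of each $I_i$. Its restrictions are therefore closed patterns on the $I_i$, and $\F(w)\ge\sum_i\K_k(I_i)$.

Conversely, suppose that $|E\setminus E^\circ|=0$ and $\sum_i\K_k(I_i)<\infty$. Adding optimal closed patterns of a common height $H$ on the $I_i$ gives $\K_k(E)\le\sum_i\K_k(I_i)+5\sigma|E|/H$, by Lemma \ref{basic}(i). Let $H\to\infty$.

Thus $\K_k(E)=\kappa\sigma^{2/3}a_k^{1/3}\sum_i|I_i|^{1/3}$ if $|E\setminus E^\circ|=0$, and $\K_k(E)=\infty$ otherwise. Since $|I|^{1/3}=\int_I|I|^{-2/3}$, integration in $t$ gives the formula.
\end{proof}

\begin{remark}
Take the shear misfit $e_0=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ of \cite{St}, with an isotropic $\C$. The stripes are horizontal or vertical, and $a_1=a_2$. We measure energies in units of $\kappa\sigma^{2/3}a_1^{1/3}$.

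Let $\Omega$ be a rectangle with sides parallel to the axes, of lengths $l_1>l_2$. Every chord has length at most $l_1$, and only chords parallel to the long side can attain it. So the unique minimizer of $J_0$ consists of one family, parallel to the long side, and $\min J_0=l_1^{1/3}l_2$.

Now let $\Omega$ be the cross $\big((-1,1)\times(-h,h)\big)\cup\big((-h,h)\times(-1,1)\big)$. A single family costs at least $2(1-h)(2h)^{1/3}$, from the two arms that it crosses. Filling the horizontal bar with horizontal stripes, and the rest with vertical ones, costs less than $7h$. So for small $h$, every minimizer of $J_0$ uses both families. By Theorem \ref{minthm}, both appear in the minimizers of $I_\epsilon$ on sets of positive measure as $\epsilon\to0$.
\end{remark}

\end{document}
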